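\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ASp}{ASp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[Ideal Classes of the Higher Weyl Algebras]
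{Ideal Classes of the Higher Weyl Algebras\\ and a Torelli Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The domains Morita equivalent to the Weyl algebra $A_n(\CC)$ are the
endomorphism rings of its projective ideals. For $n=1$ they are classified by
one integer, and all of them are rings of differential operators on curves.
We show that for $n\geq 2$ the opposite is true. To an ideal we attach a
subscheme of $\PP^{2n-1}$. If this is a smooth variety of codimension two which
is not unirational and is in sufficiently general position, then the
endomorphism ring determines the variety, and determines the ideal itself up to
an affine symplectic change of generators. It follows that the domains Morita
equivalent to $A_n$ have arbitrarily many moduli, that every finite subgroup of
$\Sp_{2n}(\CC)$ is the full automorphism group of one of them, and that they
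are not all rings of differential operators.
\end{abstract}

\maketitle

\section{Introduction}

We start from the case of the first Weyl algebra, where the problem treated in
this paper has a complete and very simple answer.

Let $A=A_n$ be the complex Weyl algebra, with generators
$x_1,\dots,x_n,y_1,\dots,y_n$ and relations $[x_i,y_j]=\delta_{ij}$,
$[x_i,x_j]=[y_i,y_j]=0$. Let $Q$ be its quotient skew field. By an
\emph{ideal} we shall mean a nonzero finitely generated right $A$-submodule
$M$ of $Q$. Its endomorphism ring is
$$
E(M)=\{q\in Q : qM\subseteq M\}\ .
$$
Up to isomorphism, the domains Morita equivalent to $A$ are exactly the
algebras $E(M)$ with $M$ projective. (All our isomorphisms are $\CC$-linear.)
For $n=1$ every ideal is projective. The work of Stafford \cite{St2}, Letzter
and Makar-Limanov \cite{LM}, Cannings and Holland \cite{CH}, Kouakou, and
Berest and Wilson \cite{BW1}, \cite{BW2} then gives the following picture (see
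\cite{BW3} for the history).

\begin{theorem}\label{T1}
The ideal classes of $A_1$ are parametrized by the disjoint union of the
Calogero--Moser spaces $\mathfrak{C}_k$, $k\geq0$. Two ideals have isomorphic
endomorphism rings if and only if they belong to the same space
$\mathfrak{C}_k$. This ring is the ring of differential operators on the curve
with coordinate ring $\CC+z^{k+1}\CC[z]$.
\end{theorem}

Thus an ideal depends on $2k$ continuous parameters, and its endomorphism ring
remembers none of them. The reason is that $\Aut(A_1)$ acts transitively on
$\mathfrak{C}_k$. It is natural to ask what becomes of Theorem~\ref{T1} for
$n\geq2$, where the automorphism group is larger still. Many domains Morita
equivalent to $A_n$ are known to arise as rings of differential operators on
varieties with cuspidal singularities (see \cite{CS}, \cite{BEG}, \cite{BN});
for recent discussions of the subject we refer to \cite{Be} and \cite{KF}. We
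know of no earlier result that decides whether these domains fall into
countably many isomorphism classes, or whether they are all rings of
differential operators. We shall see that the answer to both questions is no.
Indeed, the endomorphism ring of a sufficiently general ideal remembers
\emph{all} of its parameters.

From now on, $n\geq2$. We give $A$ the Bernstein filtration, so that $S=\gr A$
is the ring of polynomial functions on a symplectic vector space
$V=\CC^{2n}$. The automorphisms of $A$ that preserve the filtration will be
called \emph{affine}; they form the group
$\ASp=\Sp_{2n}(\CC)\ltimes\CC^{2n}$. The symbols of the elements of an ideal
$M$, divided by their greatest common divisor, span a homogeneous ideal $I_M$
of $S$. It defines a cone $Z(M)\subset V$ of codimension at least two, which
depends only on the isomorphism class of $M$. For $n=1$ such a cone has no
points other than the origin, but for $n\geq2$ it can have interesting
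geometry.

We need one notion of general position. Call a form $F\in S$ of positive
degree \emph{nilpotent} if the Poisson bracket $\{F,\,\cdot\,\}$ is a locally
nilpotent derivation of $S$. A \emph{nilpotent pencil} is a two-dimensional
space spanned by two Poisson commuting nilpotent forms of the same degree.

\begin{definition}\label{trans}
An irreducible cone $Z\subset V$ is \emph{transverse} if

(1) no nilpotent form vanishes on $Z$;

(2) no nonzero form that Poisson commutes with a nilpotent pencil vanishes on
$Z$.
\end{definition}

We shall consider the following two conditions on an ideal $M$.
\begin{itemize}
\item[(S)] The scheme $\Proj(S/I_M)$ is a smooth irreducible variety of
codimension two in $\PP(V)$, and is not unirational.
\item[(T)] The cone $Z(M)$ has a transverse irreducible component of
codimension two whose projectivization is not unirational.
\end{itemize}
Our main result is

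\begin{theorem}[Torelli theorem]\label{T2}
Let $M$ and $M'$ be projective ideals of $A_n$, $n\geq2$. Suppose that $M$
satisfies {\rm(S)} and $M'$ satisfies {\rm(T)}. Then every isomorphism
$E(M)\to E(M')$ has the form $e\mapsto q\,\psi(e)\,q^{-1}$, where $\psi$ is an
affine automorphism of $A$, $q\in Q$, and $M'=q\,\psi(M)$. In particular, a
linear symplectic map carries $Z(M)$ onto $Z(M')$.
\end{theorem}

Both conditions hold for the simplest ideals that one can write down. For
nonzero $a,b\in A$, let $M(a,b)=a^{-1}A+b^{-1}A$.

\begin{theorem}\label{T3}
Let $d\geq n\geq2$. Let $a,b\in A_n$ have degree $d$, and suppose that the
coefficients of their symbols are algebraically independent over $\QQ$; the
terms of lower degree are arbitrary. Then $M(a,b)$ is projective and satisfies
{\rm(S)} and {\rm(T)}. If $(a',b')$ is another such pair, then
$E(M(a,b))\cong E(M(a',b'))$ if and only if some affine automorphism carries
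$\CC a+\CC b$ onto $\CC a'+\CC b'$.
\end{theorem}

So these algebras depend on at least $2\binom{2n+d}{d}-4-(2n^2+3n)$ moduli.
Already two quadratic elements of $A_2$ give twelve. One of them is the modulus
of an elliptic curve, and in Section~\ref{example} we write down an explicit
family in which it varies. Since projective $A$-modules of rank two are free
(see \cite{St1}), all these algebras $E$ satisfy
$\Mat_2(E)\cong\Mat_2(A_n)$. The first example of this phenomenon, for $n=1$,
is due to Smith \cite{Sm}.

The rings in Theorem~\ref{T1} all have infinite-dimensional automorphism
groups. In contrast, we have

\begin{theorem}\label{T4}
Let $n\geq2$. Every finite subgroup of $\Sp_{2n}(\CC)$, including the trivial
one, is isomorphic to the group of all automorphisms of some domain Morita
equivalent to $A_n$. Such a domain is not isomorphic to the ring of
differential operators on any affine variety.
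\end{theorem}

In particular, every finite group occurs for some $n$.

The point of Theorem~\ref{T2} is that the abstract ring $E(M)$ determines the
Bernstein filtration. This should be compared with the Comparison Theorem of
\cite{BW2}, according to which the data attached to an ideal of $A_1$ are the
same for all weight filtrations. There is a familiar commutative model for what
we have to prove: a birational map between smooth varieties cannot contract a
divisor that is not ruled (cf.\ \cite{MM}). One would like to apply this to the
divisor at infinity of a subvariety of $V$ of codimension two. However, an
ideal of $A$ does not define any such subvariety. The cone $Z(M)$ is usually
not involutive, so it is not the characteristic variety of a module, and there
is no ring of functions on it to work with. A second difficulty is that an
isomorphism $E(M)\to E(M')$ gives, in the first place, only a Morita
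self-equivalence of $A$. We do not assume that this comes from an automorphism.

We proceed as follows. Let $Z'$ be the component of $Z(M')$ given by (T). The
given isomorphism carries $A$ onto a second Weyl algebra inside $Q$. The
symbols of its ad-nilpotent elements are nilpotent forms; this is an old idea
of Dixmier \cite{Di} and Makar-Limanov \cite{ML} (see also \cite{LM}). We then
invert all elements of $A$ whose symbols do not vanish on $Z'$. By
transversality, the resulting ring contains a large skew subfield of the second
Weyl algebra's quotient field. If the two filtrations differ, we can use
Newton's method over this skew field to bring the two ``equations'' of $M$ into
linear form. Their symbols turn out to be slices for an action of the additive
group $\CC^2$ on $V$. It follows that $Z'$ is unirational, contrary to (T).

The paper is organized as follows. Section~\ref{S2} collects elementary facts
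about symbols, nilpotent forms and localization. In Section~\ref{S3} we study
the cone of an ideal. Section~\ref{S4} contains the main argument, and
Theorem~\ref{T2} is deduced from it in Section~\ref{S5}. In Section~\ref{S6} we
check our conditions for the ideals $M(a,b)$, and in Section~\ref{S7} we prove
Theorems~\ref{T3} and~\ref{T4}. Finally, Section~\ref{S8} shows that
transversality cannot be omitted, and says what we have left open.

\section{Symbols and Localization}\label{S2}

\subsection{The Bernstein Filtration}
We write $\deg$ for the Bernstein degree on $A$ and $\sigma$ for the symbol
map. Both extend multiplicatively to the nonzero elements of $Q$, whose symbols
are homogeneous rational functions on $V$. We set $\deg0=-\infty$. If
$\deg q\leq m$, then $\sigma_m(q)$ denotes $\sigma(q)$ if $\deg q=m$, and zero
otherwise. For $p,q\in Q$ of degrees $l,m$ we have
\begin{equation}\label{comm}
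\deg\,[p,q]\leq l+m-2\ ,\qquad
\sigma_{l+m-2}([p,q])=\{\sigma(p),\sigma(q)\}\ .
\end{equation}
Conjugation in $Q$ changes neither degrees nor symbols. We use the letters
$x_i,y_i$ also for the symbols of the generators, and identify the span of the
generators with $V^*$. For functions on $V$, ``commute'' will always mean
``Poisson commute''. An element of an algebra is \emph{ad-nilpotent} if its
adjoint action on that algebra is locally nilpotent.

We shall use the standard theory of good filtrations and characteristic
varieties (see \cite{Bj}). In particular, we need Bernstein's inequality: the
characteristic variety of a nonzero finitely generated $A$-module has dimension
at least $n$.

\subsection{Nilpotent Forms}
Let $X$ be a locally nilpotent derivation of a commutative domain of
characteristic zero. For $h\neq0$, let $\vartheta(h)$ be the largest $k$ such
that $X^kh\neq0$. Then $\vartheta(hh')=\vartheta(h)+\vartheta(h')$. Hence
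$\vartheta$ extends to the quotient field, and there too it satisfies
$\vartheta(Xh)\leq\vartheta(h)-1$ (see \cite{F}). For $F\in S$ we write
$X_F=\{F,\,\cdot\,\}$.

\begin{lemma}\label{lnd}
Let $F_1,\dots,F_r$ be commuting nilpotent forms, and let $X_i=X_{F_i}$.

{\rm(a)} If $h\in S$ divides $X_ih$, then $X_ih=0$.

{\rm(b)} If $h/h'$ is a fraction in lowest terms and $X_i(h/h')$ is constant,
then $X_ih'=0$.

{\rm(c)} A nonzero homogeneous ideal stable under all the $X_i$ contains a
nonzero form killed by all the $X_i$.

{\rm(d)} Every nonzero form of positive degree in $\CC[F_1,\dots,F_r]$ is
nilpotent.
\end{lemma}

\begin{proof}
Part (a) follows by comparing values of $\vartheta$. In (b), $h'$ divides
$h\,X_ih'$, hence divides $X_ih'$, so (a) applies. For (c), start with any
nonzero form in the ideal, and apply each $X_i$ in turn as many times as is
possible without reaching zero. In (d), the derivation in question is a linear
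combination of the commuting locally nilpotent derivations $X_i$, with
coefficients in their common kernel.
\end{proof}

\subsection{Localization}
Let $\fp$ be a homogeneous prime ideal of $S$, and let $\Sigma_\fp$ be the set
of nonzero $s\in A$ with $\sigma(s)\notin\fp$. Suppose that the characteristic
variety of a finitely generated module does not contain the cone defined by
$\fp$. The same is then true of each cyclic submodule, so every element of the
module is killed by an element of $\Sigma_\fp$. Applying this to $A/sA$, we see
that $\Sigma_\fp$ is a right Ore set (this is well known; cf.\ \cite{Li}). We
set
$$
A_\fp=\{as^{-1}: a\in A,\ s\in\Sigma_\fp\}\subset Q\ .
$$
The symbol of a nonzero element of $A_\fp$ lies in the local ring $S_\fp$. The
element is invertible in $A_\fp$ if and only if its symbol is invertible in
$S_\fp$.

We record two consequences of Gaussian elimination. Let $H$ be a $2\times2$
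matrix over $A_\fp$ with entries of negative degree. Then $1+H$ is invertible
over $A_\fp$, and the entries of its inverse have degree at most zero. Next,
let $J$ be a $2\times 2$ matrix over a skew subfield of $Q$, with entries of
degree at most zero and with $\det\sigma_0(J)\neq0$. Then $J$ is invertible
over that skew field, and again the entries of the inverse have degree at most
zero.

\section{The Cone Associated to an Ideal}\label{S3}

Let $M$ be an ideal, and let $\gr M$ be the span of the symbols of its nonzero
elements. Since $sM\subseteq A$ for some nonzero $s\in A$, this is a finitely
generated graded $S$-module. We can therefore write
$$
\gr M=\chi\, I_M\ ,
$$
where $\chi$ is a homogeneous rational function and $I_M\subseteq S$ is a
homogeneous ideal whose elements have no common factor. By definition, $Z(M)$
is the zero set of $I_M$. Isomorphisms between ideals are given by left
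multiplications in $Q$, so $I_M$ depends only on the class of $M$. If $I_M=S$,
then $M$ is generated by any of its elements with symbol $\chi$. We shall often
use the fact that a rational function $\rho$ with $\rho I_M\subseteq S$ is a
polynomial.

\subsection{Local Generators}

\begin{lemma}\label{cyc}
The $A_\fp$-module $MA_\fp$ is cyclic if and only if $I_M\not\subseteq\fp$.
\end{lemma}

\begin{proof}
Suppose that $u\in M$ has symbol $\chi i$ with $i\notin\fp$. Then $i$ kills
$\gr(M/uA)$, so $MA_\fp=uA_\fp$. Conversely, if $MA_\fp=qA_\fp$, then
$\chi I_MS_\fp=\sigma(q)S_\fp$. Thus $I_MS_\fp$ is principal. As $I_M$ is not
contained in any prime of height one, $I_MS_\fp$ is the unit ideal.
\end{proof}

\begin{lemma}\label{two}
Let $\fq$ be a homogeneous prime, and suppose that $I_MS_\fq$ is generated by
two nonzero forms $i_1,i_2\in I_M$. Then there are $u_1,u_2\in M$ and
$c_1,c_2\in A$ such that
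$$
MA_\fq=u_1A_\fq+u_2A_\fq\ ,\qquad u_1c_1+u_2c_2=0\ ,
$$
and $\sigma(c_1)$, $\sigma(c_2)$ generate $I_MS_\fq$.
\end{lemma}

\begin{proof}
Choose $u_k\in M$ with symbol $\chi i_k$, and choose $h\in\Sigma_\fq$ such that
$\sigma(h)I_M\subseteq(i_1,i_2)$. Let $M_0=u_1A+u_2A$. Then $\sigma(h)$ kills
$\gr(M/M_0)$, which gives the first equation. The filtration of $M_0$ by degree
is good, so it is equivalent to the filtration defined by the generators $u_k$.
Hence there is an $r$ such that every $v\in M_0$ can be written as
$u_1p_1+u_2p_2$ with $\deg(u_kp_k)\leq\deg v+r$.

Start with any $c_1,c_2\in A$ having symbols $i_2,-i_1$. The two terms in
$v=u_1c_1+u_2c_2$ have the same degree, and $v$ has lower degree; call the
difference the deficit. If $v\neq0$, then $\sigma(vh)$ lies in
$\sigma(u_1)S+\sigma(u_2)S$. So on replacing each $c_k$ by $c_kh$ plus terms of
lower degree, we can increase the deficit. After at most $r$ steps it exceeds
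$r$. One more correction of the $c_k$ by terms of lower degree then makes
$v=0$. The final symbols are $i_2$ and $-i_1$, multiplied by a power of
$\sigma(h)$.
\end{proof}

\subsection{Endomorphisms}
Choose nonzero $u\in M$ and $s\in A$ with $sM\subseteq A$. Then
\begin{equation}\label{cond}
uAs\subseteq E(M)\ .
\end{equation}

\begin{lemma}\label{end}
Let $e$ be a nonzero element of $E(M)$, and let $F=\sigma(e)$.

{\rm(a)} We have $F\in S$ and $\{F,I_M\}\subseteq I_M$.

{\rm(b)} If $e$ is ad-nilpotent in $E(M)$ and is not a scalar, then $F$ is a
nilpotent form.
\end{lemma}

\begin{proof}
We have $FI_M\subseteq I_M$, so $F\in S$. In particular $E(M)$ has no nonzero
elements of negative degree, and its elements of degree zero are scalars.

Let $m=\deg e$, and choose $a\in A$ with symbol $F$. For $u\in M$ we have
\begin{equation}\label{eu}
(e-a)u+[a,u]=eu-ua\in M\ .
\end{equation}
If $e-a$ has degree $m-1$, then \eqref{comm} and \eqref{eu} show that its
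symbol preserves $\gr M$, and so lies in $S$. Changing $a$, we may therefore
assume that $\deg(e-a)\leq m-2$. Now \eqref{eu} gives
$$
\rho\, i+\{F,i\}\in I_M\quad\mbox{for all } i\in I_M\ ,\qquad\mbox{where }
\rho=\sigma_{m-2}(e-a)+\{F,\chi\}/\chi\ .
$$
It follows that $\rho I_M\subseteq S$, so $\rho\in S$, and hence
$\{F,I_M\}\subseteq I_M$.

In (b), $F$ has positive degree, and \eqref{comm} shows that $X_F$ is locally
nilpotent on the subalgebra $\gr E(M)$ of $S$. By \eqref{cond}, this subalgebra
contains a nonzero ideal $jS$. The function $\vartheta$ is thus defined on the
quotient field of $S$. For nonzero $h\in S$ we have
$\vartheta(j)+k\vartheta(h)=\vartheta(jh^k)\geq0$ for all $k$, so
$\vartheta(h)\geq0$. Since $X_F$ preserves $S$ and lowers $\vartheta$, it is
locally nilpotent on $S$.
\end{proof}

\begin{lemma}\label{pencil}
Let $\psi$ be an automorphism of $Q$ such that $\psi(A)=E(L)$ for some ideal
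$L$. Then $\sigma\psi(f)$ is a nilpotent form whenever $f$ is a nonconstant
polynomial in commuting elements of $V^*$. Moreover, there are algebraically
independent $f_1,f_2\in\CC[x_1,x_2]$ such that $\sigma\psi(f_1)$ and
$\sigma\psi(f_2)$ span a nilpotent pencil.
\end{lemma}

\begin{proof}
Such an $f$ is ad-nilpotent in $A$, so the first statement follows from
Lemma~\ref{end}(b). The polynomials of degree at most $k$ in $x_1,x_2$ form a
space of dimension $\binom{k+2}{2}$. On its nonzero elements the function
$\deg\psi$ takes values between $0$ and a constant multiple of $k$. So for
large $k$ we find $f_1,f_2$ such that the forms $\sigma\psi(f_i)$ have the same
degree and are not proportional. They commute by \eqref{comm}. Two such forms
are algebraically independent, and hence so are $f_1$ and $f_2$.
\end{proof}

\section{The Rigidity Theorem}\label{S4}

This section is devoted to the proof of the following statement.

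\begin{theorem}\label{rigid}
Let $M$ be an ideal satisfying {\rm(S)}. Let $Z'\subset V$ be a transverse cone
of codimension two which is not unirational, and let $\fp$ be its ideal. Let
$\psi$ be an automorphism of $Q$ such that

{\rm(i)} $\psi(A)=E(L)$ for some ideal $L$;

{\rm(ii)} $\psi(A)\subseteq A_\fp$, and $\psi(M)A_\fp$ is not a cyclic
$A_\fp$-module.

\noindent Then $\deg\psi(\ell)=1$ for every nonzero $\ell\in V^*$.
\end{theorem}

To keep $\psi$ out of the formulas, we set
$$
w=\deg\circ\,\psi\ ,\qquad\tau=\sigma\circ\psi\ ,\qquad
\tau_m=\sigma_m\circ\psi\ ,\qquad R=\psi^{-1}(A_\fp)\ .
$$
Then $A\subseteq R\subset Q$, and the module $MR$ is not cyclic. A nonzero
element $r\in R$ is invertible if and only if $\tau(r)\notin\fp S_\fp$. Formula
\eqref{comm} holds for $w$ and $\tau$. Let $N$ be the maximum of $w$ on $V^*$.
By Lemma~\ref{pencil}, $w(\ell)\geq1$ for all nonzero $\ell\in V^*$. So we
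assume that $N\geq2$, and seek a contradiction.

\subsection{The Leading Terms}
The linear map $\ell\mapsto\tau_N(\ell)$ extends to an algebra homomorphism
$g^*:S\to S$, that is, to a polynomial map $g:V\to V$, homogeneous of degree
$N$. If $s\in A$ has degree $m$, then
\begin{equation}\label{top}
w(s)\leq mN\ ,\qquad\tau_{mN}(s)=g^*\sigma(s)\ .
\end{equation}
Let $W$ be the closure of $g(V)$, and let $\fq=\ker g^*$ be its ideal.

\begin{lemma}\label{W}
We have $A_\fq\subseteq R$, $\,W\subset Z(M)$, and $1\leq\dim W\leq2n-3$.
\end{lemma}

\begin{proof}
The commutator of two elements of $V^*$ is a scalar, and $2N-2>0$. So by
\eqref{comm} the forms $g^*\ell$ commute with each other. The nonzero ones are
nilpotent, by Lemma~\ref{pencil}. Let $s\in\Sigma_\fq$ be nonconstant. By
\eqref{top} and Lemma~\ref{lnd}(d), $\tau(s)$ is a nilpotent form. As $Z'$ is
transverse, $\tau(s)\notin\fp$, so $s$ is invertible in $R$. Thus
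$A_\fq\subseteq R$.

Since $MR$ is not cyclic, neither is $MA_\fq$. By Lemma~\ref{cyc},
$W\subseteq Z(M)$. Finally, $W$ is a nonzero unirational cone, while $Z(M)$ is
irreducible of dimension $2n-2$ and is not unirational.
\end{proof}

By (S), the ideal $I_MS_\fq$ is generated by two forms whose differentials are
independent at a general point of $W$. We take $u_k$ and $c_k$ as in
Lemma~\ref{two}, and write $c$ for the column with entries $c_1,c_2$. The
symbols $\sigma(c_k)$ vanish on $W$, and their differentials are independent at
a general point of $W$. The only other property of $c$ that we need is this:
\begin{equation}\label{nounit}
\mbox{\it if $G\in\GL_2(R)$, then neither entry of $Gc$ is invertible in $R$.}
\end{equation}
Indeed, the entries of the row $(u_1,u_2)G^{-1}$ generate $MR$, and the product
of this row with $Gc$ is zero. An invertible entry of $Gc$ would make one of
the two generators redundant.

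\subsection{Choice of Coordinates}
Let $\pi:V\to\CC^{2n-2}$ be the projection that forgets $y_1$ and $y_2$.

\begin{lemma}\label{coord}
After a linear symplectic change of generators, we may assume that $\pi$ maps
$W$ birationally onto its image, and that the determinant of the matrix
$(\partial\sigma(c_k)/\partial y_j)_{j,k=1,2}$ does not vanish identically on
$W$.
\end{lemma}

\begin{proof}
We can arrange for the kernel $\Pi$ of $\pi$ to be any isotropic plane. Fix a
point $\xi\in W$ at which the two differentials are independent, and let $T$ be
their common kernel. Let $W_\xi$ be the closed cone generated by $W-\xi$. The
three cones $T$, $W$ and $W_\xi$ have dimension at most $2n-2$. Since $\Sp(V)$
is transitive on $\PP(V)$, a dimension count shows that a general isotropic
plane meets them only at the origin. For such a $\Pi$, the determinant is
nonzero at $\xi$, and $\pi$ is finite on $W$. The fibre of $\pi|_W$ through
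$\xi$ consists of $\xi$ alone. It is reduced, because the tangent space to $W$
at $\xi$ lies in $T$. Hence $\pi|_W$ is birational onto its image.
\end{proof}

Let $C\subset A$ be the subalgebra generated by all the generators except $y_1$
and $y_2$, and let $K\subset Q$ be its quotient skew field. Then $x_1,x_2$ are
central in $K$, and $[y_j,K]\subseteq K$. Take $f_1,f_2\in\CC[x_1,x_2]$ as in
Lemma~\ref{pencil}, and set
$$
F_i=\tau(f_i)\ ,\qquad X_i=X_{F_i}\ .
$$
If $\kappa\in C$ is nonzero, then $\tau(\kappa)$ is a form commuting with $F_1$
and $F_2$. By transversality it is not in $\fp$. Therefore
$$
K\subset R\ .
$$
Let $\cD\subset R$ be the ring generated by $K$, $y_1$ and $y_2$.

We call a pair $\eta=(\eta_1,\eta_2)$ \emph{admissible} if $\eta_j\in y_j+K$
and $w(\eta_j)\leq N-1$. Admissible pairs exist. Indeed, by Lemma~\ref{coord}
there are $p_j,q_j\in C$, with $\deg p_j=\deg q_j+1$ and
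$\sigma(q_j)\notin\fq$, such that $y_j\sigma(q_j)-\sigma(p_j)\in\fq$. (If
$y_j\in\fq$ we take $p_j=0$.) By \eqref{top}, the elements
$\eta_j=y_j-p_jq_j^{-1}$ then have $w(\eta_j)<N$.

For any admissible pair, the monomials
$\eta^\alpha=\eta_1^{\alpha_1}\eta_2^{\alpha_2}$ form a basis of $\cD$ as a
left vector space over $K$; their independence is seen by applying $\ad x_1$
and $\ad x_2$. The commutators $[\eta_1,\eta_2]$ and $[\eta_j,\kappa]$, for
$\kappa\in K$, lie in $K$. Set
$$
\nu\Big(\sum\kappa_\alpha\eta^\alpha\Big)=
\max_\alpha\big(w(\kappa_\alpha)+(N-1)|\alpha|\big)\ .
$$
By \eqref{comm}, reordering the factors of a product does not increase this
weight. Hence $\nu(hh')\leq\nu(h)+\nu(h')$ for $h,h'\in\cD$. Two admissible
pairs differ by elements $\kappa\in K$ with $w(\kappa)\leq N-1$, so they define
the same function $\nu$. Clearly $w\leq\nu$. For a matrix, $w$ and $\nu$ will
denote the maximum over the entries.

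\subsection{Newton's Method}
We now write admissible pairs as columns.

\begin{proposition}\label{newton}
For every $m\geq0$ there are $G\in\GL_2(R)$ and an admissible pair $\eta$ such
that $w(Gc-\eta)\leq N-1-m$.
\end{proposition}

\begin{proof}
Fix an admissible pair, and write $y_j=\eta_j+\kappa_j$. Then $w(\kappa_j)\leq N$
and $\tau_N(\kappa_j)=g^*y_j$. Let $d_k=\deg c_k$. We write $c_k$ as a
polynomial in $y_1,y_2$ with left coefficients in $C$, substitute, and move the
$\eta_j$ to the right. Give each $\eta_j$ the weight $N$ and each
$\kappa\in K$ the weight $w(\kappa)$. Every commutator that arises lowers the
total weight, so the leading terms are given by the commutative Taylor formula.
That is, $c_k=\sum_\alpha c_{k,\alpha}\eta^\alpha$, where $c_{k,\alpha}\in K$
and
\begin{equation}\label{taylor}
w(c_{k,\alpha})\leq(d_k-|\alpha|)N\ ,\qquad
\tau_{(d_k-|\alpha|)N}(c_{k,\alpha})=
\frac{1}{\alpha!}\,g^*\big(\partial_y^\alpha\sigma(c_k)\big)\ .
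\end{equation}

Since $\pi(W)\neq0$, some generator $z$ of $C$ has $w(z)=N$. Multiply $c_k$ on
the left by $z^{1-d_k}$. The coefficients of $\eta_1$ and $\eta_2$ now form a
matrix $J$ over $K$ with $w(J)\leq0$. By \eqref{taylor} and Lemma~\ref{coord},
$\det\tau_0(J)\neq0$. Multiply on the left by $J^{-1}$, and call the resulting
column $\tilde c$. It has the form
$$
\tilde c=\gamma+\eta+\sum_{|\alpha|\geq2}\gamma_\alpha\eta^\alpha\ ,\qquad
w(\gamma_\alpha)\leq(1-|\alpha|)N\ ,
$$
where $\gamma$ and the $\gamma_\alpha$ are columns over $K$. As the forms
$\sigma(c_k)$ vanish on $W$, \eqref{taylor} gives $w(\gamma)\leq N-1$. If we
remove the last factor from a monomial $\eta^\alpha$ with $|\alpha|\geq2$, what
is left of the term $\gamma_\alpha\eta^\alpha$ has $\nu\leq1-|\alpha|\leq-1$.
We have thus proved the case $m=0$ of the following assertion: for some
admissible $\eta$,
\begin{equation}\label{ind}
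\tilde c=(1+H)\eta+\gamma\ ,\qquad
\nu(H)\leq-1\ ,\qquad w(\gamma)\leq N-1-m\ ,
\end{equation}
where $H\in\Mat_2(\cD)$ and $\gamma$ is a column over $K$.

Suppose that \eqref{ind} holds for some $m$. Then $\eta'=\eta+\gamma$ is
admissible, and $\tilde c=(1+H)\eta'-H\gamma$. We have
$\nu(H\gamma)\leq N-2-m$. Expanding in the monomials in $\eta'$, we can write
$-H\gamma=\gamma'+H'\eta'$, where $\gamma'$ has entries in $K$ and
$$
w(\gamma')\leq N-2-m\ ,\qquad\nu(H')\leq-1-m\ .
$$
This gives \eqref{ind} for $m+1$, with the matrix $H+H'$. So \eqref{ind} holds
for all $m$.

Since $w(H)<0$, the matrix $1+H$ is invertible over $R$, and its inverse has
$w\leq0$. The column $(1+H)^{-1}\tilde c=\eta+(1+H)^{-1}\gamma$ is the one we
want.
\end{proof}

\subsection{Proof of Theorem~\ref{rigid}}
We have $[f_i,y_j]=\partial f_i/\partial x_j$. As $f_1$ and $f_2$ are
algebraically independent, this matrix is invertible over the central subfield
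$\CC(x_1,x_2)$ of $K$. So there is a matrix $P\in\GL_2(\CC(x_1,x_2))$ such
that, for \emph{every} admissible $\eta$, the entries $p_1,p_2$ of $P\eta$
satisfy
\begin{equation}\label{ccr}
[f_i,p_j]=\delta_{ij}\ .
\end{equation}
By \eqref{comm}, this forces $w(p_j)\geq2-w(f_j)$, a bound that does not depend
on $\eta$. Take $G$ and $\eta$ as in Proposition~\ref{newton}, with $m$ so
large that $w(PGc-P\eta)$ is less than both these bounds. Then the $j$-th entry
of $PGc$ has the same symbol $s_j=\tau(p_j)$ as $p_j$. By \eqref{nounit}, $s_j$
lies in $\fp S_\fp$. In lowest terms, therefore,
$$
s_j=h_j/h_j'\ ,\qquad h_j\in\fp\ ,\quad h_j'\notin\fp\ ,
$$
where $h_j$ and $h_j'$ are nonzero forms.

From \eqref{comm} and \eqref{ccr} we see that $X_is_j=0$ for $i\neq j$, while
$X_js_j$ is either $0$ or $1$. By Lemma~\ref{lnd}(b), $X_1$ and $X_2$ kill
$h_1'$ and $h_2'$. If $X_js_j$ were zero, they would also kill $h_j$, which
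contradicts the transversality of $Z'$. Hence $X_is_j=\delta_{ij}$.

The derivations $X_1,X_2$ generate an algebraic action of the group $\CC^2$ on
$V$. It preserves the open set $U$ where $h_1'h_2'\neq0$, and the map
$(s_1,s_2):U\to\CC^2$ is equivariant for the action of $\CC^2$ on itself by
translations. Therefore $U\cong U_0\times\CC^2$, where $U_0$ is the zero set of
$s_1$ and $s_2$. In particular $U_0$ is irreducible of dimension $2n-2$, and it
is unirational, being an image of $U$. But $Z'\cap U$ is a non-empty closed
subset of $U_0$ of the same dimension, so it is all of $U_0$. Thus $Z'$ is
unirational. This contradiction completes the proof. \qed

\section{Proof of Theorem~\ref{T2}}\label{S5}

Let $\varphi:E(M)\to E(M')$ be an isomorphism. Both rings are Noetherian
domains. Their quotient skew field is $Q$: by \eqref{cond}, it contains a
conjugate $uAu^{-1}$ of $A$. Hence $\varphi$ extends to an automorphism of $Q$.

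Let $M^*=\{q\in Q: qM\subseteq A\}$. We have $MM^*=E(M)$, because $M$ is
projective, and $M^*M=A$, because $A$ is simple. The last equation shows that
$M^*$ is finitely generated as a right $E(M)$-module. Therefore
$$
L=\varphi(M^*)\,M'
$$
is an ideal of $A$. We claim that
\begin{equation}\label{L}
\varphi(M)\,L=M'\ ,\qquad E(L)=\varphi(A)\ .
\end{equation}
The first equation is clear, and so is the inclusion
$\varphi(A)\subseteq E(L)$. Conversely, let $qL\subseteq L$. Then
$\varphi(M)\,q\,\varphi(M^*)$ preserves $M'$, so it lies in $\varphi(E(M))$.
Multiplying by $\varphi(M^*)$ on the left and by $\varphi(M)$ on the right, we
find that $q\in\varphi(A)$.

Let $Z'$ be the component of $Z(M')$ given by (T), and let $\fp$ be its ideal.
We first show that $I_L\not\subseteq\fp$. Otherwise $\fp$, having height two,
would be a minimal prime over $I_L$. By Lemmas~\ref{pencil} and~\ref{end}(a),
$I_L$ is stable under the derivations coming from a nilpotent pencil. In
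characteristic zero, a derivation that preserves an ideal preserves its minimal
primes (see \cite{Se}). So by Lemma~\ref{lnd}(c), $\fp$ would contain a nonzero
form commuting with the pencil. This is excluded by transversality.

By Lemma~\ref{cyc}, we now have $LA_\fp=qA_\fp$ for some $q\in Q$. Let
$\psi=q^{-1}\varphi(\,\cdot\,)\,q$. Then \eqref{L} gives
$$
\psi(A)=E(q^{-1}L)\subseteq A_\fp\ ,\qquad
\psi(M)A_\fp=q^{-1}\varphi(M)LA_\fp=q^{-1}M'A_\fp\ .
$$
The last module is not cyclic, again by Lemma~\ref{cyc}. So
Theorem~\ref{rigid} applies, and $\deg\varphi(\ell)=\deg\psi(\ell)=1$ for all
nonzero $\ell\in V^*$.

The map $\ell\mapsto\sigma_1\varphi(\ell)$ is thus a linear bijection of $V^*$.
Hence every linear form is the symbol of an element of $E(L)$. By
Lemma~\ref{end}(a), $I_L$ is stable under all partial derivatives, so $I_L=S$.
This means that $L$ is cyclic, and we may choose $q$ above so that $L=qA$. Then
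$\psi(A)=E(A)=A$, so $\psi$ is an automorphism of $A$. It preserves the degrees
of the generators, so it is affine. Finally,
$M'=\varphi(M)\,qA=q\,\psi(M)$. \qed

\section{Ideals with Two Generators}\label{S6}

\subsection{Unimodular Pairs}
Recall that $M(a,b)=a^{-1}A+b^{-1}A$.

\begin{lemma}\label{pairs}
Let $a,b\in A$ have the same degree $d>0$ and coprime symbols, and suppose that
$Aa+Ab=A$. Then $M=M(a,b)$ is projective, and $I_M=(\sigma(a),\sigma(b))$. Two
such pairs define isomorphic ideals if and only if they span the same subspace
of $A$.
\end{lemma}

\begin{proof}
The kernel of the map $(p,q)\mapsto a^{-1}p+b^{-1}q$ from $A^2$ onto $M$
consists of the pairs $(at,-bt)\in A^2$ with $t\in Q$. Since $Aa+Ab=A$, such a
$t$ lies in $A$, and the kernel $(a,-b)A$ is a direct summand of $A^2$. So $M$
is projective.

Write a nonzero element of $M$ as $a^{-1}p+b^{-1}q$, with
$\max(\deg p,\deg q)$ as small as possible. If the leading terms cancelled,
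then by coprimality $(\sigma(p),\sigma(q))$ would be a multiple of
$(\sigma(a),-\sigma(b))$. We could then lower the maximum by subtracting an
element of the kernel. Hence $\gr M=\sigma(a)^{-1}S+\sigma(b)^{-1}S$, which
gives $I_M$.

It follows also that the elements of least degree in $M$, together with zero,
form the space $\CC a^{-1}+\CC b^{-1}$. An isomorphism between two such ideals
shifts degrees by a constant, so it lifts to an automorphism of $A^2$ given by
a scalar matrix in $\GL_2(\CC)$. This must match the kernels, whose generators
are unique up to a scalar factor. So the two pairs have the same span. The
converse is clear from the presentation of $M$.
\end{proof}

\subsection{A Criterion for Transversality}
We do not know how to list the nilpotent forms. However, we can degenerate them
to monomials. Let $\theta_i=x_iy_i\in S$. Fix $\lambda,\mu\in\Qb^{\,n}$ such
that the numbers $\lambda_i\mu_j-\lambda_j\mu_i$ ($i<j$) are linearly
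independent over $\QQ$, and set
$$
\alpha_0=\sum\lambda_i\theta_i\ ,\qquad\beta_0=\sum\mu_i\theta_i\ .
$$

\begin{proposition}\label{crit}
Let $\cO\subset\CC$ be a valuation ring containing $\Qb$, with residue field
$\Qb$. Let $\alpha,\beta$ be forms with coefficients in $\cO$ that generate a
prime ideal of $S$. Suppose that their reductions are nonzero, are coprime, and
lie in $(\alpha_0,\beta_0)$. Then the cone $\alpha=\beta=0$ is transverse.
\end{proposition}

\begin{proof}
If $Y$ is a linear space of forms of some degree, the reductions of those of
its elements that have coefficients in $\cO$ make up a space of the same
dimension over $\Qb$. Two coprime forms generate an ideal whose Hilbert
function depends only on their degrees. So the reduction of the ideal
$(\alpha,\beta)$ is generated by the reductions of $\alpha$ and $\beta$, and
hence lies in $(\alpha_0,\beta_0)$. A nonzero reduction of a nilpotent form is
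nilpotent, and commuting forms have commuting reductions. Thus if
Definition~\ref{trans} fails, then $(\alpha_0,\beta_0)$ contains either a
nilpotent form, or a nonzero form $h$ that commutes with a nilpotent pencil.

Now grade $S$ by $\ZZ^n$, giving $x_i$ and $y_i$ the weights $e_i$ and $-e_i$,
and order the weights lexicographically. The Poisson bracket and the ideal
$(\alpha_0,\beta_0)$ respect this grading. Passing to components of highest
weight preserves nilpotence, commutation, and the dimension of a linear space.
We may therefore assume that the nilpotent form, or else the form $h$ and a
basis of the pencil, are homogeneous for the new grading too.

Call a monomial \emph{pure} if it is not divisible by any $\theta_i$. A form of
fixed weight can be written as $F=m\,p(\theta)$, with $m$ a pure monomial and
$p$ a polynomial. If $y_i$ does not divide $m$, then
$\{F,x_i\}=-x_i\,m\,\partial p/\partial\theta_i$. If $F$ is nilpotent, this
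vanishes by Lemma~\ref{lnd}(a). If $y_i$ divides $m$, we can argue in the same
way with $y_i$ in place of $x_i$. So a nilpotent form of fixed weight is a
scalar multiple of a pure monomial. Such a form does not belong to
$(\theta_1,\dots,\theta_n)$, and this disposes of the first alternative.

In the second alternative, the pencil is spanned by two distinct pure monomials
of the same degree. Their product is nilpotent, so it is also pure. For some
indices $i$ we now make the substitution $(x_i,y_i)\mapsto(y_i,-x_i)$, which
only changes the signs of $\lambda_i$ and $\mu_i$. In this way we may assume
that the monomials are $x^k$ and $x^l$, with $k,l\in\ZZ^n$ linearly
independent. Write $h=x^r p(\theta)$, where $r\in\ZZ^n$ and $p$ is a
polynomial. Then $\{x^k,h\}=x^{k+r}\sum k_i\,\partial p/\partial\theta_i$.
Hence $p$ is invariant under translation in the directions $k$ and $l$. On the
other hand, since $h\in(\alpha_0,\beta_0)$, the polynomial $p$ vanishes on the
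subspace $\lambda\cdot\theta=\mu\cdot\theta=0$. This subspace is complementary
to the span of $k$ and $l$, because
$$
(\lambda\cdot k)(\mu\cdot l)-(\lambda\cdot l)(\mu\cdot k)=
\sum_{i<j}(\lambda_i\mu_j-\lambda_j\mu_i)(k_il_j-k_jl_i)\neq0\ .
$$
So $p=0$, a contradiction.
\end{proof}

\subsection{Generic Pairs}
Let $\Gamma$ be a finite subgroup of $\Sp_{2n}(\Qb)$. Let $d=j|\Gamma|$, where
$j\geq n$, and let $S_d^\Gamma$ be the space of invariant forms of degree $d$.
We call a point of a vector space defined over $\Qb$ \emph{generic} if its
coordinates are algebraically independent over $\Qb$. For a form $h$, we write
$\Nm h=\prod_{\gamma\in\Gamma}\gamma h$.

\begin{proposition}\label{generic}
Let $a,b\in A$ be elements whose symbols $(\alpha,\beta)$ are a generic point
of $S_d^\Gamma\times S_d^\Gamma$. Then $Aa+Ab=A$, and $M(a,b)$ satisfies
{\rm(S)} and {\rm(T)}.
\end{proposition}

\begin{proof}
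The norms of linear forms have no common zero in $\PP(V)$. So the invariant
forms of degree $|\Gamma|$ define a finite morphism on $\PP(V)$, and so do
those of degree $d$. By Bertini's theorem, $\alpha=\beta=0$ is a smooth
complete intersection. It has positive dimension, so it is connected, and the
ideal $(\alpha,\beta)$ is prime. Its canonical bundle $\cO(2d-2n)$ has a
nonzero section, so it is not unirational.

Next we show that $Aa+Ab=A$. The idea of using a generic symbol for such a
purpose comes from Bernstein and Lunts \cite{BL}. The left ideal $Aa+Ab$
contains all the elements $(\ad a)^kb$. Hence the characteristic variety of
$A/(Aa+Ab)$ lies in the cone
$$
Y=\{\xi\in V:\ \alpha(\xi)=0\ ,\ \ (X_\alpha^k\beta)(\xi)=0\ \mbox{ for all }
k\geq0\}\ .
$$
By Bernstein's inequality, it is enough to show that $\dim Y<n$. This is an
open condition on $(\alpha,\beta)$, defined over $\Qb$. We may thus fix a
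smooth hypersurface $\alpha=0$, and check the condition for general $\beta$.

Let $Y_0$ be the set of nonzero points $\xi$ of the cone $\alpha=0$ at which
the vector field $X_\alpha$ is proportional to the Euler field. At such a
point $d\alpha$ is a nonzero multiple of the Liouville form. The Liouville form
therefore vanishes on the smooth part of $Y_0$. So $Y_0$ is isotropic, and
$\dim Y_0\leq n$. A general $\beta$ vanishes on no component of $Y_0$, and then
$\dim(Y\cap Y_0)<n$.

If $\xi\neq0$ is any other point of the cone $\alpha=0$, the integral curve of
$X_\alpha$ through $\xi$ has non-constant image in $\PP(V)$. Hence there are
invariant forms $h_1,h_2$ of degree $|\Gamma|$ whose ratio is not constant on
this curve. The $j+1$ forms $h_1^ih_2^{j-i}$ are linearly independent on it. So
the requirement $\xi\in Y$, which says that $\beta$ vanishes along the curve,
imposes at least $j+1>n$ linear conditions on $\beta$. As $\xi$ runs over a
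variety of dimension $2n-1$, it follows that $\dim(Y\setminus Y_0)<n$ for
general $\beta$. Thus $Aa+Ab=A$, and Lemma~\ref{pairs} gives (S).

It remains to check transversality. The pairs $(\lambda,\mu)$ allowed in
Proposition~\ref{crit} are Zariski dense. We can therefore choose one for which
the quadrics $\alpha_0,\beta_0$ are irreducible and $\beta_0$ is not
proportional to any $\gamma\alpha_0$. Choose also linear forms $\ell,\ell'$
over $\Qb$ such that $\ell'$ is not proportional to any $\gamma\ell$. Then
$$
\alpha_*=\Nm\alpha_0\cdot(\Nm\ell)^{j-2}\ ,\qquad
\beta_*=\Nm\beta_0\cdot(\Nm\ell')^{j-2}
$$
are coprime elements of $S_d^\Gamma$ that lie in $(\alpha_0,\beta_0)$. Since
$(\alpha,\beta)$ is generic, there is a homomorphism from the $\Qb$-algebra
generated by its coordinates to $\Qb$ which specializes $(\alpha,\beta)$ to
$(\alpha_*,\beta_*)$. This extends to a valuation ring of $\CC$, with values
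still in $\Qb$ (see \cite{AM}, Theorem~5.21). Proposition~\ref{crit} now gives
(T).
\end{proof}

\subsection{An Example}\label{example}
Let $n=2$, let $t$ be any transcendental number, and let
$$
a=x_1y_1+t\,(x_2^2+y_2^2)\ ,\qquad b=x_2y_2+t\,(x_1^2+y_1^2)\ .
$$
Denoting the symbols by $\alpha$ and $\beta$, we find that
$$
\{\alpha,\{\alpha,\beta\}\}=4t\,(x_1^2+y_1^2)-16\,t^2x_2y_2\ .
$$
So $\gr(Aa+Ab)$ contains $x_2y_2$ and $x_1^2+y_1^2$. By symmetry it contains
$x_1y_1$ and $x_2^2+y_2^2$ too. These four forms have no common zero except the
origin, so $Aa+Ab=A$.

The quadric $\alpha+s\beta$ is singular for the four distinct values
$s=\pm2t$, $\pm1/(2t)$. Hence $\alpha=\beta=0$ is a smooth elliptic curve,
isomorphic to the double cover of $\PP^1$ branched at these points. It is
transverse by Proposition~\ref{crit}: we specialize $t$ to $0$ and take
$\lambda=(1,0)$, $\mu=(0,1)$. By Theorem~\ref{T2}, the ring $E(M(a,b))$
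determines this elliptic curve. The $j$-invariant of the curve is a non-constant
rational function of $t$. We thus obtain a continuum of non-isomorphic domains
Morita equivalent to $A_2$.

\section{Proof of Theorem~\ref{T3} and Theorem~\ref{T4}}\label{S7}

The first assertion of Theorem~\ref{T3} is the case $\Gamma=1$ of
Proposition~\ref{generic}, together with Lemma~\ref{pairs}. By
Theorem~\ref{T2}, the two endomorphism rings are isomorphic if and only if
$M(a',b')\cong\psi(M(a,b))$ for some $\psi\in\ASp$. As
$\psi(M(a,b))=M(\psi(a),\psi(b))$, the second assertion follows from
Lemma~\ref{pairs}.

For Theorem~\ref{T4} we need

\begin{lemma}\label{aut}
If a projective ideal $M$ satisfies {\rm(S)} and {\rm(T)}, then $\Aut E(M)$ is
isomorphic to the stabilizer in $\ASp$ of the class of $M$.
\end{lemma}

\begin{proof}
Let $\psi$ belong to the stabilizer, so that $q\,\psi(M)=M$ for some $q\in Q$.
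The units of $E(M)$ have degree zero, so they are scalars, and $q$ is unique up
to a scalar factor. Hence $\psi\mapsto q\,\psi(\,\cdot\,)\,q^{-1}$ is a
homomorphism from the stabilizer to $\Aut E(M)$. It is surjective by
Theorem~\ref{T2}. If $\psi$ is in the kernel, then $\psi(\ell)=q^{-1}\ell q$
for all $\ell\in V^*$. So $\psi(\ell)-\ell=q^{-1}[\ell,q]$ is an element of $A$
of negative degree, and is therefore zero.
\end{proof}

Now let $\Gamma$ be a finite subgroup of $\Sp_{2n}(\CC)$. After conjugation, we
may suppose that it is defined over $\Qb$. Fix $m$ with $2m>\dim\ASp+4$, and
let $d=j|\Gamma|$ with $j\geq\max(n,2m)$. Let $(a,b)$ be a generic pair of
$\Gamma$-invariant elements of $A$ of degree at most $d$. By
Proposition~\ref{generic}, Lemma~\ref{pairs} and Lemma~\ref{aut}, the
automorphism group of $E=E(M(a,b))$ is the stabilizer of $\CC a+\CC b$ in
$\ASp$. We have to show that this is no larger than $\Gamma$.

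Symmetrization is an $\ASp$-equivariant linear isomorphism $S\to A$, so we may
regard $(a,b)$ as a $\Gamma$-invariant polynomial map $V\to\CC^2$. Fix
$\psi\in\ASp\setminus\Gamma$ and $G\in\GL_2(\CC)$. For general points
$\xi_1,\dots,\xi_m\in V$, the $2m$ points $\xi_i$ and $\psi\xi_i$ lie in
distinct $\Gamma$-orbits. Since $d\geq2m|\Gamma|$, invariant polynomials of
degree at most $d$ can take arbitrary values on these orbits. So the equation
$(a,b)\circ\psi=G\,(a,b)$ imposes at least $2m$ independent linear conditions
on $(a,b)$. Letting $\psi$ and $G$ vary, we see that the pairs with stabilizer
larger than $\Gamma$ form a constructible set of positive codimension, defined
over $\Qb$. A generic pair does not belong to it. Hence $\Aut E\cong\Gamma$.

Finally, suppose that $E$ were the ring of differential operators on an affine
variety $X$. The centre of $E$ is $\CC$, and $E\neq\CC$, so there would be a
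function $f$ on $X$ that is not central in $E$. Functions are ad-nilpotent, so
$\exp(s\ad f)$, $s\in\CC$, would be an infinite group of automorphisms of $E$.
That completes the proof of Theorem~\ref{T4}.

\section{The Role of the Hypotheses}\label{S8}

Condition (S) alone is not enough for Theorem~\ref{T2}. To see that, let $n=2$,
let $a=x_1y_2+x_2^2$, and let $b$ be a general element of degree two. The
symbols define a smooth elliptic curve. The count of conditions in the proof of
Proposition~\ref{generic} shows that $Aa+Ab=A$; in this case the integral
curves with constant image in $\PP(V)$ fill just one line. So
$M=b\,M(a,b)=A+ba^{-1}A$ is projective and satisfies (S). However, $a$ is
ad-nilpotent. Therefore $a^kb\in Aa$ for large $k$, and then $a^k\in E(M)$.
Since $E(M)\subset A[a^{-1}]$, the element $a^k$ is ad-nilpotent in $E(M)$. For
$k\geq2$ the automorphism $\exp(\ad a^k)$ does not preserve degrees, so it is
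not of the form given in Theorem~\ref{T2}.

We have thus not classified all the domains Morita equivalent to $A_n$. Ideals
like the one just considered, and those coming from cuspidal varieties, may
well be moved around by automorphisms as freely as the ideals of $A_1$. It
would be interesting to know whether the birational class of a smooth
non-ruled variety $\Proj(S/I_M)$ is an invariant of $E(M)$ even when
transversality fails. Also, our criterion for transversality needs a
transcendental parameter. We do not know whether the algebras in
Theorem~\ref{T4} can be chosen to be defined over a number field.

\end{document}
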